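# Foliations of Simply Connected Five-Manifolds by Complex Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth codimension-one foliation of the five-sphere by complex surfaces. This answers a question left open by Meersseman and Verjovsky. More generally, we show that every almost contact structure on a closed simply connected five-manifold is homotopic to such a foliation. We regard almost contact structures as sections of a twistor bundle and lift them to a seven-sphere bundle of spinors, which reduces the problem to realizing a homology group and a Chern class. These data are then realized by loops of rational surfaces and of K3 surfaces.

*2020 Mathematics Subject Classification:* 32V05; 57R30; 53C28; 32Q60

## 1 Introduction

The problem of deciding which almost complex manifolds are complex has an odd-dimensional counterpart: which closed manifolds carry a smooth codimension-one foliation by complex manifolds? Such a foliation is also called a *Levi-flat structure*. In dimension three the leaves are Riemann surfaces and integrability is automatic, so the Reeb foliation gives an example on $S^3$. The first case in which integrability is a real condition is $S^5$. It plays the role that $S^6$ has played for complex structures (see [En26] for recent work on the latter).

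Lawson [La71] foliated $S^5$ in codimension one, and A'Campo [AC71] did the same for all simply connected closed five-manifolds. Thurston [Th76] then showed that every hyperplane field on a closed manifold is homotopic to a foliation. None of these results gives complex leaves. Meersseman and Verjovsky [MV02] published a construction of a Levi-flat structure on $S^5$, but later found that their manifold is not the sphere [MV11]. They also proved that Lawson's foliation admits no such structure [MV09], although it is leafwise symplectic by a theorem of Mitsumatsu [Mi18]. To our knowledge, the question for $S^5$ has been open since the correction appeared.

Our first main result (Theorem 5.3) is that **the five-sphere carries a Levi-flat structure**. It has exactly one compact leaf, a product of two elliptic curves. On one side of this leaf, the leaves are products of an elliptic curve with $\mathbb C$. On the other side, they are rational elliptic surfaces with one fiber removed. The foliation also has a leafwise Kähler metric (Proposition 5.4).

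A Levi-flat structure has an underlying almost contact structure, that is, a cooriented hyperplane field with a complex structure. Our second main result (Theorem 6.2) is that **every almost contact structure on a closed simply connected five-manifold is homotopic to a Levi-flat structure**. In particular, such a manifold is foliated by complex surfaces if and only if it is spin$^c$. The corresponding statement for contact structures is due to Geiges [Ge91].

To identify homotopy classes in Theorem 6.2, we use the approach of Granja and Milivojević [GM22] to almost complex structures on six-manifolds. They write the twistor space as a projectivized spinor bundle and lift its sections to a bundle of seven-spheres. In Section 3 we apply this to $TM\oplus\mathbb R$. It recovers the classification of almost contact structures known from obstruction theory [Ge91]. With Barden's theorem, it shows that a simply connected almost contact five-manifold is determined, up to diffeomorphism and homotopy, by $H_2$ and the divisibility of $c_1$. We may therefore build foliations while keeping track of these two invariants only.

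The constructions of Section 4 draw on several earlier ideas. Spinning the pages of an open book around a compact leaf goes back to [La71]. Reeb components with complex leaves, and their gluing along compact leaves, are used in [MV02]. Kasuya, Kodama, Mitsumatsu and Mori [KKMM] exhibited Lawson's foliation as a pullback of the Reeb foliation. The new step is to let the complex structure of the page vary, along a loop of pencils of plane curves in which one member stays fixed. In Section 5 we find such a loop whose vanishing cycles form a basis of the homology of the page.

### Notation and conventions

Smooth means $C^\infty$. Manifolds are connected, homology and cohomology have integer coefficients unless indicated otherwise, and $S^1=\mathbb R/\mathbb Z$.

An almost contact structure $(\xi,J)$ orients the manifold. It is *Levi-flat* if $\xi$ is tangent to a foliation and $J$ is integrable on each leaf. By [Ni57], this is equivalent to the existence of smooth foliated charts that are holomorphic along the leaves. A *closed transversal* is an embedded circle transverse to the foliation. A *smooth family* of compact complex surfaces over $S^1$ is a Levi-flat five-manifold whose leaves are the compact fibers of a bundle over $S^1$.

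If $M$ is simply connected we identify $H^2(M)$ with $\operatorname{Hom}(H_2(M),\mathbb Z)$. The *divisibility* of a class is then the integer $d\ge 0$ such that its image is $d\mathbb Z$.

## 2 Preliminaries

We collect here the facts we need about open books and five-manifolds. For Picard–Lefschetz theory we refer to [AGV88, Chapters 1–2].

Let $W$ be a compact oriented simply connected four-manifold with nonempty connected boundary. Then $H_1(W,\partial W)=0$, the group $H_2(W)$ is free, and the intersection pairing identifies $H_2(W,\partial W)$ with its dual. Let $\phi$ be a diffeomorphism of $W$ equal to the identity near $\partial W$. The *open book* $M(W,\phi)$ is obtained from the mapping torus of $\phi$ by gluing $\partial W\times D^2$ to its boundary $\partial W\times S^1$. The *variation* of $\phi$ is
$$\operatorname{var}_\phi\colon H_2(W,\partial W)\to H_2(W),\qquad [c]\mapsto[\phi(c)-c].$$

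**Lemma 2.1.** *The manifold $M=M(W,\phi)$ is simply connected, and the inclusion of $W$ induces an isomorphism $\operatorname{coker}(\operatorname{var}_\phi)\cong H_2(M)$.*

*Proof.* The fundamental group of the mapping torus is generated by a circle $\{x\}\times S^1$ with $x\in\partial W$, and this circle bounds a disc in $M$. Cutting $M$ along a page gives
$$H_i(M,W)\cong H_i\big(W\times[0,1],\partial(W\times[0,1])\big)\cong H_{i-1}(W,\partial W).$$
Thus $H_2(M,W)=0$, and the connecting map $H_3(M,W)\to H_2(W)$ is $\pm\operatorname{var}_\phi$. ∎

The monodromy around a nondegenerate critical point of a holomorphic function of three variables is a Dehn twist about the vanishing sphere. The class $\delta$ of this sphere satisfies $\delta\cdot\delta=-2$, and the variation of the twist is $x\mapsto(x\cdot\delta)\delta$.

**Lemma 2.2.** *Let $\tau_1,\dots,\tau_k$ be Dehn twists whose classes $\delta_1,\dots,\delta_k$ are part of a basis of $H_2(W)$, and let $\phi=\tau_k\circ\dots\circ\tau_1$. Then the image of $\operatorname{var}_\phi$ is the span of the $\delta_i$.*

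*Likewise, suppose $\phi$ is the product of the reflections in vectors $\delta_i$ of square $-2$ which are part of a basis of a unimodular lattice. Then the image of $\phi-1$ is their span.*

*Proof.* Applying the twists one at a time gives $\operatorname{var}_\phi(x)=\sum a_i\delta_i$, where
$$a_i=x\cdot\delta_i+\sum_{j<i}a_j\,(\delta_j\cdot\delta_i).$$
The integers $x\cdot\delta_i$ can be prescribed arbitrarily. Since the system is triangular with unit diagonal, so can the $a_i$. In the lattice case the same formula computes $\phi(x)-x$. ∎

Finally we recall the classification of five-manifolds. The torsion subgroup of $H_2$ of a closed oriented five-manifold carries a nonsingular skew-symmetric linking form $\operatorname{lk}$ with values in $\mathbb Q/\mathbb Z$.

**Theorem 2.3** (Wall [Wa62], Barden [Ba65, Theorem 2.2]). *Let $M$ and $M'$ be closed oriented simply connected five-manifolds.*

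1. *For every torsion class $x\in H_2(M)$ we have $\operatorname{lk}(x,x)=\frac12\langle w_2(M),x\rangle$.*
2. *Every isomorphism $H_2(M)\to H_2(M')$ preserving $\operatorname{lk}$ and $w_2$ is induced by an orientation-preserving diffeomorphism.*

## 3 Twistor spaces of five-manifolds

In this section we reduce the existence problem for Levi-flat structures to the realization of two invariants.

Let $M$ be an oriented Riemannian five-manifold. Set $E=TM\oplus\mathbb R$, and let $\nu$ be the unit section of the second summand. Denote by $Z_+\to M$ the bundle of orthogonal complex structures on $E$ inducing its orientation. It is the restriction of the positive twistor space of $M\times\mathbb R$, and its fiber is $\mathrm{SO}(6)/\mathrm U(3)\cong\mathbb{CP}^3$.

A section $J$ of $Z_+$ determines the unit vector field $-J\nu$ on $M$, together with a complex structure on its orthogonal complement $\xi\subset TM$. This identifies sections of $Z_+$ with orthogonal almost contact structures inducing the given orientation, and $(E,J)\cong\xi\oplus\mathbb C$. By polar decomposition, every almost contact structure is homotopic to an orthogonal one.

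**Proposition 3.1.** *An oriented five-manifold $M$ has an almost contact structure if and only if it is spin$^c$. If $H^2(M)$ has no two-torsion, then two almost contact structures with the same orientation and the same first Chern class are homotopic.*

*Proof.* The first Chern class of an almost contact structure is an integral lift of $w_2$. Conversely, a spin$^c$ structure on $E$ gives a positive spinor bundle $S$ of complex rank four, and $Z_+\cong\mathbb P(S)$ [GM22, Sections 2 and 3]. The unit sphere bundle of $S$ has fiber $S^7$, so it has a section over $M$.

Now let $\sigma$ and $\sigma'$ be two sections of $Z_+$. Using the spin$^c$ structure of $\sigma$, we have $S=\mathbb C\oplus\Lambda^2_{\mathbb C}E$, and $\sigma$ corresponds to the first summand [GM22, Proposition 3.1 and the proof of Theorem 4.1]. Let $x\in H^2(Z_+)$ be the first Chern class of the dual tautological line bundle. Then $H^2(Z_+)=H^2(M)\oplus\mathbb Zx$ and $\sigma^*x=0$.

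The pullback of $E$ to $Z_+$ has a tautological complex structure, whose first Chern class has degree two on each fiber [GM22, Lemma 2.1]. This class therefore equals $c_1(\sigma)+2x$, and so
$$c_1(\sigma')=c_1(\sigma)+2\,\sigma'^*x.$$
If the Chern classes agree, then $\sigma'^*x=0$, so the line subbundle of $S$ defined by $\sigma'$ is trivial. Hence both sections lift to the unit sphere bundle of $S$. The lifts are homotopic, since $S^7$ is six-connected and $M\times[0,1]$ has dimension six. ∎

**Corollary 3.2.** *Let $(M,\xi)$ be a closed simply connected almost contact five-manifold, and let $d$ be the divisibility of $c_1(\xi)$. Then*
$$H_2(M)\cong\mathbb Z^m\oplus(\mathbb Z/k_1)^2\oplus\dots\oplus(\mathbb Z/k_n)^2, \tag{3.1}$$
*with $m\ge1$ if $d\ne0$. If $(M',\xi')$ is another such manifold with isomorphic $H_2$ and the same $d$, then some diffeomorphism $M\to M'$ pulls $\xi'$ back to a structure homotopic to $\xi$.*

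*Proof.* The class $w_2$ is the reduction of $c_1$, so it vanishes on torsion. By Theorem 2.3(1), the linking form is alternating. A nonsingular alternating form on a finite abelian group is a sum of standard forms on groups $(\mathbb Z/k)^2$, and it is determined up to isomorphism by the group. This gives (3.1), as well as an isometry between the torsion subgroups for $M$ and $M'$.

On free complements to the torsion subgroups, choose bases in which both Chern classes are $(d,0,\dots,0)$. We obtain an isomorphism $H_2(M)\to H_2(M')$ preserving $\operatorname{lk}$ and $c_1$, and hence $w_2$. Now apply Theorem 2.3(2) and Proposition 3.1. ∎

## 4 Levi-flat structures from families of complex surfaces

We give two constructions. The first turns a suitable loop of complex surfaces into a Levi-flat open book. The second joins two Levi-flat manifolds.

### 4.1 Fibered surfaces over the Reeb foliation

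We will need explicit coordinates on the Reeb foliation. Let $T=\mathbb C/(\mathbb Z+i\mathbb Z)$, with coordinate $\theta_1+i\theta_2$. For $0<|\rho|<1$ put
$$r=\exp(1/|\rho|),\qquad v=\rho^2\exp(-1/|\rho|),$$
and set $v(0)=0$. Foliate $T\times(-1,1)$ by the kernel of the smooth form which equals $d\rho+v\,d\theta_1$ for $\rho\ge0$ and $d\rho-v\,d\theta_2$ for $\rho\le0$. The leaves project to $T$ by local diffeomorphisms, and we give them the induced complex structure.

On the half $\rho>0$, the functions
$$z=\exp\big(2\pi(r+i\theta_2)\big),\qquad s=\theta_1-r\in S^1 \tag{4.1}$$
give a diffeomorphism onto the region $|z|>\exp(2\pi \mathrm e)$ in $\mathbb C\times S^1$. The function $s$ is constant on the leaves. Along a leaf $dr=d\theta_1$, so $z$ is holomorphic there. On the half $\rho<0$ the same holds for
$$z'=\exp\big(2\pi(r-i\theta_1)\big),\qquad s'=\theta_2-r.$$
Gluing a copy of $\mathbb C\times S^1$ to each half gives a closed Levi-flat three-manifold. It is the union of two solid tori whose meridians are the $\theta_2$-circles and the $\theta_1$-circles respectively, so it is $S^3$. Note that for large $|z|$, the circles $\{z\}\times S^1$ of the first solid torus are meridians of the second.

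Let $D$ be a compact Riemann surface. A *loop of fibered surfaces with fiber $D$* consists of:

- a smooth family $\mathcal Y\to S^1$ of compact complex surfaces $Y_s$;
- a smooth map $z\colon\mathcal Y\to\mathbb{CP}^1$ whose restriction to each $Y_s$ is holomorphic and has $\infty$ as a regular value;
- a diffeomorphism $z^{-1}(\infty)\cong D\times S^1$ over $S^1$ which is holomorphic for each $s$.

The other fibers of $z$ may be singular, and their complex structures may vary.

Put $w=1/z$ and $\Delta=\{|w|<1/R\}$ with $R$ large. By Ehresmann's theorem, the given identification extends to a smooth trivialization
$$\{|z|>R\}\cong D\times\Delta\times S^1 \tag{4.2}$$
over $\Delta\times S^1$. The *page* is $W=\{|z|\le 2R\}\subset Y_0$; its interior is diffeomorphic to $Y_0\setminus D$. A connection on $\mathcal Y\to S^1$ which is trivial in (4.2) gives a *monodromy* $\phi\colon W\to W$ equal to the identity near $\partial W$.

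Two choices of (4.2) differ by a map $\Delta\times S^1\to\operatorname{Diff}(D)$ which is the identity on $\{0\}\times S^1$. Contracting $\Delta$ shows that they are isotopic, so the variation of $\phi$ does not depend on the choice. Loops with the same initial surface, map and fiber can be concatenated, after making them constant near $s=0$. Their monodromies then compose.

**Proposition 4.1.** *Given a loop of fibered surfaces with fiber $D$, the open book $M(W,\phi)$ has a Levi-flat structure with a closed transversal. Its leaves are the surfaces $Y_s\setminus D$, one copy of $D\times T$, and a circle of copies of $D\times\mathbb C$. Its first Chern class restricts to $c_1(W)$ on the page.*

*Proof.* Let $V\subset S^3$ be the complement of $\{|z|\le R\}\times S^1$. Use (4.2) to glue
$$M=\big(\mathcal Y\setminus z^{-1}(\infty)\big)\cup(D\times V)$$
along $D\times(\Delta\setminus\{0\})\times S^1$. The circles $\{z\}\times S^1$ are meridians of the solid torus $V$, so $M$ is the open book.

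Foliate the first piece by the level sets of $s$, and the second by the pullback of the Reeb foliation. These agree on the overlap. The leaves of the first piece have the given complex structure $J$, and those of the second have the product structure $J_0$. We use $J$ on the first piece and $J_0$ on its complement, which is a union of leaves. The result is integrable on each leaf. It remains to prove that it is smooth along $\rho=0$.

Let $X_1$ and $X_2$ be the lifts of $\partial/\partial\theta_1$ and $\partial/\partial\theta_2$ tangent to the Reeb foliation. Together with a local frame of $TD$, they form a smooth frame for the leaves near $\rho=0$. For $\rho>0$, formula (4.1) gives
$$X_1w=-2\pi w,\qquad X_2w=-2\pi i w,\qquad X_1s=X_2s=0.$$
Thus, in the coordinates $(w,s)$, the fields $X_1$ and $X_2$ extend smoothly to $D\times\Delta\times S^1$ and vanish at $w=0$.

The difference $K=J-J_0$ is also smooth on $D\times\Delta\times S^1$. It takes values in $TD$, since $w$ is holomorphic for both structures. Its restriction to $TD$ vanishes at $w=0$, since the fiber at infinity is identified holomorphically with $D$. The vectors $KX_1$ and $KX_2$ vanish there as well. Each matrix entry of $K$ in our frame therefore has the form
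$$g_1\operatorname{Re}w+g_2\operatorname{Im}w, \tag{4.3}$$
with $g_1$ and $g_2$ smooth functions of $w$, $s$ and the point of $D$.

Now express (4.3) in the coordinates $(\theta_1,\theta_2,\rho)$. We have $|w|=\exp(-2\pi r)$. Each derivative of positive order of $s$ or of $\log w$ is bounded by a constant times a power of $r$. Hence each derivative of (4.3) is $O\big(r^N\exp(-2\pi r)\big)$ for some $N$, and tends to zero as $\rho\to0^+$. So $K$ extends smoothly by zero to $\rho\le0$.

Any circle $\{x\}\times\{w\}\times S^1$ with $w\neq0$ is a closed transversal. The last assertion holds because $W$ is a domain in a leaf. ∎

### 4.2 Sums along closed transversals

Let $B\subset\mathbb C^2$ be the open unit ball.

**Lemma 4.2.** *A closed transversal $\gamma$ in a Levi-flat five-manifold has a neighborhood isomorphic to $B\times S^1$ with the product structure, in which $\gamma=\{0\}\times S^1$.*

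*Proof.* The leafwise exponential map gives a tubular neighborhood with a projection $s$ to $\gamma=S^1$ whose fibers are open subsets of leaves. Choose a complex trivialization of $\xi|_\gamma$.

Near a short arc of $\gamma$, take a foliated holomorphic chart and compose it with a complex affine map depending on $s$. This gives a leafwise holomorphic map to $\mathbb C^2$ which vanishes on $\gamma$ and whose leafwise derivative there is the chosen trivialization. All three properties survive patching with a partition of unity in the variable $s$. If $\zeta$ is the patched map, then $(\zeta,s)$ is a diffeomorphism near $\gamma$. Rescaling $\zeta$ finishes the proof. ∎

**Proposition 4.3.** *Let $M$ and $M'$ be closed Levi-flat five-manifolds with closed transversals $\gamma$ and $\gamma'$, and suppose $M$ is simply connected. There is a closed Levi-flat five-manifold $M''$, with a closed transversal, which is the union of $M\setminus\gamma$, $M'\setminus\gamma'$ and one compact leaf. Moreover:*

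1. *$\pi_1(M'')$ is the quotient of $\pi_1(M')$ by the normal closure of $\gamma'$.*
2. *If $\gamma'$ has infinite order in $H_1(M')$, then $H_2(M'')\cong H_2(M)\oplus H_2(M')$. On the two summands, $c_1$ evaluates as it does on $M$ and $M'$.*

*Proof.* Consider
$$N=\big\{(y,u)\in(\mathbb C^2\setminus\{0\})\times\mathbb R:\ |u|\,|y|<1\big\}\big/\ (y,u)\sim(2y,u/2).$$
The level sets of $u$ define a Levi-flat structure on $N$, in which $u=0$ is a Hopf surface. The map $(y,u)\mapsto(y/|y|,\log_2|y|,u|y|)$ is a diffeomorphism onto $S^3\times S^1\times(-1,1)$.

On each of the halves $u>0$ and $u<0$, the map
$$(y,u)\mapsto(|u|y,\ \log_2|u|)$$
is a leafwise holomorphic diffeomorphism onto $(B\setminus\{0\})\times S^1$. Using Lemma 4.2, identify the two halves with punctured neighborhoods of $\gamma$ and $\gamma'$. We choose the directions of the two circle parameters so that the coorientations match. This defines $M''$, and a parallel copy of $\gamma$ is a closed transversal in it.

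The Hopf surface $S^3\times S^1$ divides $M''$ into two compact pieces, with interiors $M\setminus\gamma$ and $M'\setminus\gamma'$. Up to direction, its circle factor is homotopic to $\gamma$ on one side and to $\gamma'$ on the other. Removing a submanifold of codimension four changes neither $\pi_1$ nor $H_2$. So (1) follows from van Kampen's theorem.

For (2), use the Mayer–Vietoris sequence. We have $H_2(S^3\times S^1)=0$, and $H_1(S^3\times S^1)\to H_1(M')$ is injective. The claim about $c_1$ holds because the structures on $M\setminus\gamma$ and $M'\setminus\gamma'$ are unchanged. ∎

## 5 Pencils of plane curves and the five-sphere

We now produce the loops to which Proposition 4.1 will be applied.

Let $D=\{f=0\}\subset\mathbb{CP}^2$ be a smooth curve of degree $b\ge3$. Assume that some line $\{l=0\}$ meets $D$ in a single point $o$. This holds for every smooth cubic, with $o$ a flex. It also holds for the Fermat curve $x_0^b=x_1^b+x_2^b$, with $l=x_0-x_1$.

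Let $\mathcal Q$ be the set of forms of degree $b$ having exactly $b^2$ distinct zeros on $D$. It is the complement of a proper algebraic subset of a complex vector space, so it is path connected. For $q\in\mathcal Q$, let $Y_q\subset\mathbb{CP}^1\times\mathbb{CP}^2$ be the closure of
$$W_q=\{(z,x)\in\mathbb C\times\mathbb{CP}^2:\ zf(x)=q(x)\}.$$
The surface $Y_q$ is the blowup of the plane at the points $f=q=0$. Near $z=\infty$ its equation is $f=wq$. Hence $\infty$ is a regular value of $z$, and the fiber over it is $D$ for every $q$. A smooth loop in $\mathcal Q$ thus gives a loop of fibered surfaces with fiber $D$. We identify the homology of the page with that of $W_q=Y_q\setminus D$.

Write $h$ for the pullback of the hyperplane class of $\mathbb{CP}^2$. Adjunction in $\mathbb C\times\mathbb{CP}^2$ gives
$$c_1(W_q)=(3-b)h. \tag{5.1}$$

**Lemma 5.1.** *For every $q\in\mathcal Q$, the surface $W_q$ is simply connected and $h\colon H_2(W_q)\to\mathbb Z$ is surjective. There are loops in $\mathcal Q$ based at $q$ whose monodromies are Dehn twists, and whose vanishing classes form a basis of $\ker h$.*

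*Proof.* The assertions can be transported along paths in $\mathcal Q$, so it suffices to prove them for one $q$. Choose $q\in\mathcal Q$ with $q(o)\ne0$, and consider the function $g=q/l^b$ on the affine curve $D\setminus\{o\}$. Adding a generic small linear function to $g$, we may assume that its finitely many critical points are nondegenerate and have distinct values. The form $q-\lambda l^b$ belongs to $\mathcal Q$ exactly when $\lambda$ is a regular value of $g$.

The total space of this one-parameter family is
$$\mathcal W=\{(\lambda,z,x)\in\mathbb C^2\times\mathbb{CP}^2:\ \lambda\, l(x)^b+zf(x)=q(x)\}.$$
For $x=o$ the equation has no solution. For every other $x$ it defines an affine line in $\mathbb C^2$. Therefore $\mathcal W$ is an affine line bundle over $\mathbb{CP}^2\setminus\{o\}$. In particular it is smooth and homotopy equivalent to $S^2$, and $h$ generates $H^2(\mathcal W)$.

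We next find the critical points of $\lambda\colon\mathcal W\to\mathbb C$. At such a point the derivative of the equation with respect to $z$ vanishes, so $x\in D\setminus\{o\}$. Work in the affine chart $l=1$, with local coordinates $(t,f)$ near $x$. Writing $q=g(t)+f\,a(t,f)$, we obtain
$$\lambda=g(t)-f\cdot\big(z-a(t,f)\big).$$
The functions $t$, $f$ and $z-a$ are local coordinates on $\mathcal W$. Hence the critical points of $\lambda$ correspond to those of $g$, have the same values, and are nondegenerate.

Adding the divisor $z=\infty$ makes $\lambda$ proper, and $(\lambda,w)$ is a submersion along this divisor. So the family is trivial near infinity over any bounded disc, and Picard–Lefschetz theory applies. Join $0$ to the critical values by embedded paths meeting only at $0$. The associated loops have Dehn twists as monodromies, with classes $\delta_1,\dots,\delta_\mu$. Up to homotopy, $\mathcal W$ is obtained from $W_q$ by attaching a three-cell along each vanishing sphere.

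It follows that $\pi_1(W_q)=\pi_1(\mathcal W)=1$. Since $H_3(\mathcal W)=0$, the homology sequence of the pair is
$$0\to\mathbb Z^\mu\xrightarrow{\ (\delta_1,\dots,\delta_\mu)\ }H_2(W_q)\xrightarrow{\ h\ }\mathbb Z\to0.$$
This proves the remaining assertions. ∎

**Corollary 5.2.** *For every $d\ge0$ there is a closed simply connected Levi-flat five-manifold $M_d$, with a closed transversal, such that $H_2(M_d)\cong\mathbb Z$ and $c_1$ has divisibility $d$.*

*Proof.* Take the Fermat curve of degree $b=d+3$, concatenate the loops of Lemma 5.1, and apply Proposition 4.1. By Lemmas 2.1 and 2.2, the resulting manifold is simply connected and has second homology $H_2(W_q)/\ker h\cong\mathbb Z$. By (5.1), its first Chern class is $-d$ times a generator. ∎

To obtain the sphere we must kill the remaining class. Loops in $\mathcal Q$ cannot do this, because they all preserve $h$. For cubics, however, the same fibered surface can be blown down to the plane in more than one way.

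**Theorem 5.3.** *The sphere $S^5$ carries a smooth codimension-one foliation by complex surfaces. For any elliptic curve $D$, it can be chosen so that its leaves are one copy of $D\times T$, copies of $D\times\mathbb C$, and complements of a fiber isomorphic to $D$ in rational elliptic surfaces.*

*Proof.* Embed $D$ as a plane cubic, with a flex as the origin of the group law. Nine distinct points of $D$ are cut out by a cubic exactly when their sum is zero. Three distinct points are collinear exactly when their sum is zero. We can therefore choose $q\in\mathcal Q$ with no three of its zeros $p_1,\dots,p_9$ collinear. Write $Y=Y_q$ and $W=W_q$, and let $e_1,\dots,e_9$ be the exceptional curves. Lemma 5.1 gives loops whose vanishing classes $\delta_1,\dots,\delta_\mu$ form a basis of $\ker h$.

Let $e_1',e_2',e_3'$ be the proper transforms of the three lines joining $p_1,p_2,p_3$ in pairs, and put $e_i'=e_i$ for $i\ge4$. These are nine disjoint $(-1)$-curves. Contracting them gives a second plane, related to the first by a quadratic Cremona transformation. If $h'$ is its hyperplane class, then
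$$h=2h'-e_1'-e_2'-e_3'. \tag{5.2}$$

The function $z$ is a quotient of two anticanonical sections of $Y$. They descend to cubic forms $q'$ and $f'$ on the second plane, whose common zeros are the nine distinct images of the $e_i'$. Since $D\cdot e_i'=1$, the curve $D$ maps isomorphically onto $\{f'=0\}$. Thus $(Y,z,D)$ is also the fibered surface associated with $f'$ and $q'$.

Apply Lemma 5.1 to this second description. It gives further loops of fibered surfaces with fiber $D$, starting at $(Y,z,D)$, whose monodromies are Dehn twists. Their vanishing classes generate $\ker h'\subset H_2(W)$. We claim that one of these classes, say $\delta_0$, satisfies $h(\delta_0)=\pm1$.

Let $\delta'$ be any of them. Its image in $H_2(Y)$ has the form $\sum n_ie_i'$. We have $\sum n_i^2=2$ because $\delta'\cdot\delta'=-2$, and $\sum n_i=0$ because $\delta'\cdot D=0$. So the image is $e_i'-e_j'$ for some $i\neq j$, and (5.2) gives $h(\delta')\in\{0,1,-1\}$. On the other hand, the exact sequence
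$$H_2(W)\to H_2(Y)\xrightarrow{\ \cdot D\ }\mathbb Z$$
shows that $e_1'-e_4'$ lifts to $H_2(W)$. Any lift lies in $\ker h'$ and has $h=1$. Hence $h$ cannot vanish on all the classes $\delta'$, which proves the claim.

Consequently $\delta_0,\delta_1,\dots,\delta_\mu$ is a basis of $H_2(W)$. Concatenate the corresponding loops. By Lemma 2.2, the variation of the resulting monodromy is surjective. By Lemma 2.1, the open book is simply connected with $H_2=0$, so it is diffeomorphic to $S^5$ by Theorem 2.3. Proposition 4.1 supplies the foliation and the description of its leaves. ∎

**Proposition 5.4.** *The foliation of Theorem 5.3 has a smooth leafwise Kähler form.*

*Proof.* Locally in $s$, the surfaces $Y_s$ form a family of submanifolds of $\mathbb{CP}^1\times\mathbb{CP}^2$. A partition of unity in $s$ gives a smooth family of Kähler forms $\omega_s$, which we rescale so that $D$ has area one. Fix an area form $\omega_D$ of total area one, and solve
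$$\omega_D=\omega_s|_D+i\partial\bar\partial u_s$$
smoothly in $s$. Extend $u_s$ constantly along $\Delta$ in (4.2).

Choose a cutoff function $0\le\chi(w)\le1$ equal to one near $0$. Take its support so small that $\omega_s+i\partial\bar\partial u_s$ is positive on the fibers of $z$ over it. The closed $(1,1)$-form
$$\omega_s'=\omega_s+i\partial\bar\partial(\chi u_s)$$
restricts on each of those fibers to a convex combination of positive forms. Elsewhere it equals $\omega_s$. By compactness, $\omega_s'+Cz^*\omega_{\mathrm{FS}}$ is Kähler for all $s$ once $C$ is large.

Let $\eta$ be a smooth leafwise area form on the Reeb foliation. Since $\omega_{\mathrm{FS}}(X_1,X_2)$ is bounded near $\rho=0$, we may scale $\eta$ so that $\eta\ge C\omega_{\mathrm{FS}}$ on the first open solid torus. Pull $\eta$ back to $S^5$. Then $\omega_s'+\eta$ is Kähler on $Y_s\setminus D$. In the frame used for Proposition 4.1, the coefficients of $\omega_s'-\omega_D$ have the form (4.3). Hence $\omega'_s+\eta$ extends smoothly by $\omega_D+\eta$ over the remaining leaves. ∎

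## 6 On the homotopy classes of Levi-flat structures

By Corollary 3.2, it remains to add prescribed summands to $H_2$ without changing the divisibility of $c_1$. We do this with families of K3 surfaces.

Let $\Lambda=U^3\oplus E_8(-1)^2$ be the K3 lattice, where $U$ is the hyperbolic plane. Let $\mathrm O^+(\Lambda)$ be the group of isometries preserving the orientation of positive definite three-planes. We use the following standard result ([Bo86], [Hu16, Chapter 7]). The moduli space of marked K3 surfaces is a non-Hausdorff complex manifold carrying a universal family, and $\mathrm O^+(\Lambda)$ preserves each of its connected components.

**Lemma 6.1.** *Let $G$ be $\mathbb Z$, or $(\mathbb Z/k)^2$ with $k\ge1$. There is a closed Levi-flat five-manifold $N_G$ such that $\pi_1(N_G)\cong\mathbb Z$ is generated by a closed transversal, $H_2(N_G)\cong G$, and $c_1$ vanishes on $H_2(N_G)$.*

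*Proof.* Let $\phi\in\mathrm O^+(\Lambda)$. Join a marked K3 surface to its translate under $\phi$ by a smooth path which is constant near its ends. Pull back the universal family and identify the two ends. We obtain a smooth family over $S^1$ with monodromy $\phi^{\pm1}$.

The fundamental group of the total space is infinite cyclic and generated by any section, which is a closed transversal. The Wang sequence identifies $H_2$ with $\operatorname{coker}(\phi-1)$. This group is generated by classes in a fiber, and $c_1$ vanishes on those. It therefore suffices to find $\phi$ with $\operatorname{coker}(\phi-1)\cong G$.

Let $A\in\mathrm{SL}_3(\mathbb Z)$ be multiplication by $t$ on $\mathbb Z[t]/(t^3+kt-1)$. Then $\operatorname{coker}(A-1)\cong\mathbb Z/k$, and the same holds for the inverse transpose of $A$. Let $\phi$ act by $A\oplus(A^{-1})^{\mathsf T}$ on $U^3=\mathbb Z^3\oplus(\mathbb Z^3)^*$. On each $E_8(-1)$, let it act by the product of the eight simple reflections.

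The group $\mathrm{SL}_3(\mathbb R)$ is connected and the reflections act trivially on $U^3$, so $\phi\in\mathrm O^+(\Lambda)$. By Lemma 2.2, $\phi-1$ is surjective on each $E_8(-1)$. Its cokernel is thus $(\mathbb Z/k)^2$. To obtain $\mathbb Z$, take $k=1$ and omit one of the sixteen reflections. ∎

**Theorem 6.2.** *Every almost contact structure on a closed simply connected five-manifold is homotopic to a Levi-flat structure. In particular, a closed simply connected five-manifold has a smooth codimension-one foliation by complex surfaces if and only if it is spin$^c$.*

*Proof.* Let $(M,\xi)$ be given, with $H_2(M)$ as in (3.1) and $c_1(\xi)$ of divisibility $d$. If $d=0$, start with the Levi-flat $S^5$ of Theorem 5.3. If $d>0$, start with $M_d$ from Corollary 5.2.

Applying Proposition 4.3 with $M'=N_G$ gives another simply connected Levi-flat manifold with a closed transversal. Its second homology has gained a summand $G$, on which $c_1$ vanishes. Do this once with $G=(\mathbb Z/k_i)^2$ for each $i$. Then do it with $G=\mathbb Z$ until the rank of $H_2$ is $m$.

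The result has the same second homology and the same divisibility as $(M,\xi)$. By Corollary 3.2, its Levi-flat structure pulls back to one on $M$ which is homotopic to $\xi$. The last assertion follows from Proposition 3.1, since foliations of simply connected manifolds are coorientable. ∎

**Example 6.3.**

1. On $S^2\times S^3$ with a fixed orientation, the homotopy classes of almost contact structures are indexed by $c_1\in2\mathbb Z$. The product of $\mathbb{CP}^1$ with the Reeb foliation has $c_1=\pm2$. By Theorem 6.2, all the other classes are realized as well.
2. Every simply connected spin rational homology five-sphere is foliated by complex surfaces.
3. The Wu manifold $\mathrm{SU}(3)/\mathrm{SO}(3)$ is not spin$^c$, so none of its codimension-one foliations has a Levi-flat structure.

The structure on the sphere also lets us kill the class of any closed transversal.

**Corollary 6.4.** *Every finitely presented group is the fundamental group of a closed five-manifold foliated by complex surfaces.*

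*Proof.* Write the group as the quotient of $\pi_1(\Sigma)$, for a compact Riemann surface $\Sigma$, by the normal closure of finitely many elements $a_1,\dots,a_n$. Give $\Sigma\times\mathbb{CP}^1\times S^1$ the product structure, and let $t$ be the class of the last factor. The classes $t,ta_1,\dots,ta_n$ are represented by graphs of loops in $\Sigma$. Placed over distinct points of $\mathbb{CP}^1$, these graphs are disjoint closed transversals. Apply Proposition 4.3(1) along each of them, with $M=S^5$. ∎

**Remark 6.5.** Smoothness cannot be improved to real analyticity in Theorems 5.3 and 6.2. A closed simply connected manifold has no real analytic codimension-one foliation [Ha58]. Our arguments do not decide whether Theorem 6.2 holds for other fundamental groups, or whether $S^{2n+1}$ has a Levi-flat structure for $n\ge3$.
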